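\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\cw}{\operatorname{cw}}
\newcommand{\lcw}{\operatorname{lcw}}
\newcommand{\mim}{\operatorname{mim}}
\newcommand{\simv}{\operatorname{sim}}
\newcommand{\bool}{\operatorname{bool}}

\title{Polynomial Inapproximability of Clique-Width and Its Relatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many graph problems become easy once the graph has been built with few labels. The smallest number of labels is the clique-width, and published hardness results exclude only constant-factor approximations of it. I prove polynomial hardness: for every $\varepsilon>0$ it is NP-hard to distinguish $N$-vertex graphs of linear clique-width at most $N^{1/2+\varepsilon}$ from graphs of clique-width at least $N^{1-\varepsilon}$. Unless $\mathrm{P}=\mathrm{NP}$, clique-width therefore has no $N^{1/2-\varepsilon}$-approximation, and no polynomial-time algorithm builds every graph of clique-width $t$ with $t^{2-\varepsilon}$ labels. This holds even when a vertex order of cut-rank at most $N^{\varepsilon}$ is supplied, and the proof does not use the PCP theorem. For the values of Boolean-width, mim-width and sim-width, I obtain the optimal hardness factor $N^{1-\varepsilon}$.
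\end{abstract}

\noindent\textbf{Keywords:} clique-width, hardness of approximation, monotone circuits, Nerode equivalence, rank-width, Boolean-width

\section{Introduction}

Take twenty vertices, and add a new vertex for each subset of the twenty, adjacent to the members of that subset. We can build this graph one vertex at a time, giving two built vertices the same label when no unbuilt vertex tells them apart. If the twenty come first, 22 labels suffice, because each later vertex receives all its edges at once. If they come last, the construction needs more than a million. The smallest number of labels over all constructions, tree-shaped ones included, is the \textit{clique-width} \citep{cer,co}. Given a construction with few labels, many hard problems yield to dynamic programming \citep{cmr}, at a cost that grows quickly with the number of labels.

How close to the optimum a polynomial-time algorithm can come has remained open. \citet{frrs} proved that computing clique-width is NP-hard, even up to a sublinear additive error. \citet{yamazaki} excluded constant factors under the Small Set Expansion Hypothesis, and \citet{bonnet} recently excluded them under $\mathrm{P}\neq\mathrm{NP}$. Bonnet's reduction covers treewidth as well, which can be approximated within $O(\sqrt{\log N})$ \citep{fhl}. These results leave room for clique-width to be as easy to approximate as treewidth. I show that it is not: every factor $N^{1/2-\varepsilon}$ is NP-hard.

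Call two vertices of a set equivalent when they have the same neighbors outside the set. A construction needs a label for each class. The number of classes can fall from a million to a handful when a few chosen vertices join the set, as in the opening example. A group of vertices can thus act as a logic gate: it is cheap to build after its inputs and expensive to build before them. I wire such groups into a monotone circuit. The circuit's inputs keep distinct labels until its output has been built, so a cheap construction must reach the output from few inputs.

The reduction then needs a circuit for which the number of inputs required is very hard to estimate. I make the inputs spell out an encoding of each prefix of a truth assignment. A small set of inputs is consistent with few prefixes, and a hash function separates them. Once separated, they can be decoded and checked without negation. The resulting circuit is large, but composing it with itself makes its size negligible beside the gap. The same composition keeps the number of wires across a suitable order small. The hard graphs therefore come with an order of small cut-rank, so the difficulty lies in passing from rank to labels.

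The equivalence is the graph form of the relation of \citet{nerode}, and its connection with clique-width is standard \citep{lr,rao}. That clique-width can be exponential in treewidth is due to \citet{cr}. \citet{os} approximate clique-width through rank-width with an exponential loss. Two recent papers treat a small number of labels. One proves that deciding clique-width at most 92 is NP-complete \citep{para}, and the other gives a fixed-parameter 2-approximation \citep{fpt}. In my instances the clique-width is polynomial in $N$, which is consistent with that algorithm.

Light inputs of monotone circuits have their own literature. \citet{abmp} amplified hardness by self-composition, and \citet{ds} obtained almost polynomial factors for formulas of depth three. \citet{umans} used dispersers to obtain polynomial factors for circuits that compute monotone functions but may contain negations. \citet{marx} used perfect hashing for the parameterized problem, recently revisited by \citet{glrz}. I borrow the composition, the encoding by expanding graphs and the hashing from this line of work. The expanders are those of \citet{guv}.

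Boolean-width \citep{btv}, mim-width \citep{vatshelle} and sim-width \citep{kkst} measure cuts more generously than clique-width does. Constant factors are known to be hard for them \citep{sv,yamazaki,bonnet}. A separate, short reduction gives the optimal exponent for all three. It uses a graph power, as \citet{cln} do for induced matchings.

Section~\ref{sec:labels} defines the state at a cut and states the main theorem. Section~\ref{sec:circuits} constructs the circuit, Section~\ref{sec:graphs} turns it into a graph, and Section~\ref{sec:relatives} treats the three related parameters. Section~\ref{sec:conclusion} says what remains open. The longer proofs are in the Appendix.

\section{Labels and the State at a Cut}\label{sec:labels}

Consider first a single gate. Let $A$ and $B$ be sets of $\lambda$ vertices each, and let $R$ have one vertex for each pair $(x,y)$ of $\lambda$-bit words. Join $(x,y)$ to the subset of $A$ that $x$ describes and to the subset of $B$ that $y$ describes. Built alone, $R$ has $2^{2\lambda}$ classes. Built after $A$, or after $B$, it has only $2^{\lambda}$. So $R$ behaves as the disjunction of $A$ and $B$, and building it too early squares its cost. Showing the whole pair to both sets, enlarged to $2\lambda$ vertices, gives a conjunction.

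\subsection{Expressions and Classes}

Graphs are finite and simple, $N$ is the number of vertices, and $[t]=\{1,\dots,t\}$. Logarithms are to base two.

\begin{definition}[Clique-Width]
A \textit{$t$-expression} builds a graph with labels in $[t]$ by four operations: create a labeled vertex; take a disjoint union; add all edges between the vertices of two distinct labels; rename one label to another. The expression is \textit{linear} if one operand of every union is a single vertex. The \textit{clique-width} $\cw(G)$ and the \textit{linear clique-width} $\lcw(G)$ are the least $t$ for which $G$ has a $t$-expression and a linear $t$-expression, respectively.
\end{definition}

\begin{definition}[Classes and Cut-Rank]
Two vertices of $S\subseteq V(G)$ lie in the same \textit{class} of $S$ if they have the same neighbors in $V(G)\setminus S$. Write $c(S)$ for the number of classes. The \textit{cut-rank} of $S$ is the rank over $\mathbb{F}_2$ of the adjacency matrix between $S$ and $V(G)\setminus S$.
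\end{definition}

The following standard lemma lets us count classes in place of labels.

\begin{lemma}[Labels and Classes]\label{lem:labels}
\leavevmode
\begin{enumerate}
\item The vertex set $S$ of any subexpression of a $t$-expression for $G$ has $c(S)\le t$.
\item If $c(S)\le t$ for every prefix $S$ of some order of $V(G)$, then $\lcw(G)\le t+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every edge that leaves $S$ is added after the subexpression, and later operations treat vertices of equal label alike. This gives part 1. For part 2, keep one label for each class of the current prefix $S$, and create the next vertex $v$ with a spare label. Since $v\notin S$, it is adjacent to all or none of each class, so its edges to $S$ can be added label by label. Each class of $S\cup\{v\}$ is a union of classes of $S$ and possibly $\{v\}$, so renaming restores the invariant.
\end{proof}

\subsection{The Gap Theorem}

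\begin{theorem}[Polynomial Gap for Clique-Width]\label{thm:main}
For every $\varepsilon\in(0,1/4)$ there is a deterministic polynomial-time algorithm that maps a 3-CNF formula $\varphi$ to an $N$-vertex graph $G$ and an order of $V(G)$ such that:
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $\cw(G)\le\lcw(G)\le N^{1/2+\varepsilon}$.
\item If $\varphi$ is unsatisfiable, then $\cw(G)\ge N^{1-\varepsilon}$.
\item In both cases every prefix of the order has cut-rank at most $N^{\varepsilon}$.
\end{enumerate}
\end{theorem}

The proof, given in the Appendix, combines the results of Sections~\ref{sec:circuits} and~\ref{sec:graphs}.

\begin{corollary}[Inapproximability]
Let $\eta\in(0,1/2)$. Unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm approximates clique-width or linear clique-width within $N^{1/2-\eta}$. Nor does one find an expression with at most $t^{2-\eta}$ labels for every graph of clique-width $t$. Both statements hold even if the algorithm is given an order whose prefixes have cut-rank at most $N^{\eta}$.
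\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\varepsilon=\eta/6$. Both $(1/2+\varepsilon)+(1/2-\eta)$ and $(1/2+\varepsilon)(2-\eta)$ are less than $1-\varepsilon$, so either algorithm would decide satisfiability.
\end{proof}

\section{Monotone Circuits with a Polynomial Gap}\label{sec:circuits}

A \textit{monotone circuit} is an acyclic network of inputs and of AND and OR gates. Each gate has two distinct predecessors, there are no constants, and one gate is the output. The circuit \textit{accepts} a set of inputs if the output is true when exactly those inputs are true. Its \textit{size} counts inputs and gates.

\begin{theorem}[Gap for Light Inputs]\label{thm:circuit}
For every $\delta>0$ there are a constant $b$ and a polynomial-time algorithm with the following property. Given a 3-CNF formula $\varphi$ on a sufficiently large number $n$ of variables, it returns a power of two $k\ge n$ and a monotone circuit $M$ with $r$ inputs and size $s$. Writing $g=k^2$, we have $g<r\le g^{1+\delta}$ and $s\le g^{b}$, and:
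\begin{enumerate}
\item If $\varphi$ is satisfiable, $M$ accepts a set of at most $k$ inputs.
\item If $\varphi$ is unsatisfiable, $M$ accepts no set of at most $g$ inputs.
\end{enumerate}
\end{theorem}

The threshold $g$ is nearly the number of inputs, whereas the size may be a large power of $g$. The proof is in the Appendix. It uses one published result, which I state with error parameter $1/2$.

\begin{theorem}[Unbalanced Expanders; \citealp{guv}]\label{thm:guv}
Fix $\alpha>0$. For all $n$ and $2\le K\le 2^n$ there is a map $\Gamma:\{0,1\}^n\times[D]\to[R]$, computable in time polynomial in $n$, with
\[
D=O\bigl((n\log K)^{1+1/\alpha}\bigr),\qquad R\le D^2K^{1+\alpha},
\]
such that $|\Gamma(A\times[D])|\ge D|A|/2$ for every set $A$ of at most $K$ strings.
\end{theorem}

\section{From Circuits to Graphs}\label{sec:graphs}

Throughout this section fix $M,r,s,k,g$ as in Theorem~\ref{thm:circuit}, write $k=2^{\lambda}$, and fix an integer $C\ge1$.

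\subsection{The Tower}

\begin{definition}[Tower]\label{def:tower}
Take the complete $r$-ary tree of height $C$, and place a \textit{block} at each of its vertices. A block of height $0$ is a single node, called a \textit{leaf}, which is its own output. A block of height $j\ge1$ is a copy of the gates of $M$ whose $i$th input is the output of its $i$th child. Let $o$ be the output of the top block. Add a node $\rho$, the \textit{collector}, which is an AND gate with the single predecessor $o$. Each node has the height of its block, and $\rho$ has height $C$.
\end{definition}

The \textit{standard order} lists the blocks in post-order, lists the gates of each block with predecessors first, and ends with $\rho$. Every node comes after its predecessors. For a node $v$, the \textit{frontier} $L(v)$ consists of $v$ and the earlier nodes that have a successor at or after $v$.

\begin{lemma}[Small Frontiers]\label{lem:frontier}
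Every node $v$ has $|L(v)|\le(C+1)s$.
\end{lemma}

\begin{proof}
We have $L(\rho)=\{o,\rho\}$. Let $v$ lie in the block $B$, which has at most $s$ nodes. A member of $L(v)$ outside $B$ is the output of an earlier block whose parent is $B$ or comes after $B$. A subtree is an interval of the post-order, so that parent is $B$ or an ancestor of $B$. There are at most $C$ such parents, each with $r\le s$ children.
\end{proof}

\subsection{The Graph}

Let $\nu$ be the number of nodes, and put $m=2\lambda C+\lceil\log\nu\rceil$. Give each node other than $o$ and $\rho$ a distinct \textit{tag} in $\{0,1\}^m$.

\begin{definition}[The Graph of the Tower]\label{def:graph}
A node $u$ of height $j$ contributes the vertices
\[
V_u=\{(u,\iota,z):\iota\in[m],\ z\in\{0,1\}^{2\lambda j}\}.
\]
Call $\iota$ the \textit{column} of a vertex and $z$ its \textit{row}. Each column of $u$ has $g^j$ vertices, and I call $g^j$ the \textit{weight} of $u$. A predecessor $a$ of $u$ \textit{reads} a word $z^a$ from the row $z$. At an AND gate $z^a=z$. At an OR gate the first predecessor reads the first half of $z$ and the second reads the second half. The graph $G$ has two kinds of edges.
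\begin{enumerate}
\item \textit{Wire edges.} If $a$ is a predecessor of $u$, then $(u,\iota,z)$ is adjacent to the whole of column $\iota'$ of $a$ whenever $z^a$ has a $1$ in position $\iota'$.
\item \textit{Tag edges.} If the tag of $u$ has a $1$ in position $\iota$, then all of $V_u$ is adjacent to the whole of column $\iota$ of $\rho$.
\end{enumerate}
\end{definition}

No pair of nodes is joined by both kinds of edges, since $o$ has no tag. Each $V_u$ is an independent set. Table~\ref{tab:cost} shows what a column costs.

\begin{table}[h]
\centering
\caption{Classes in one fully built column of a node of height $j$}\label{tab:cost}
\begin{tabular}{llll}
\toprule
Node & Ready when & If ready & If not ready\\
\midrule
Leaf & always & $1$ & \\
AND gate & all predecessors are built & $1$ & $g^j$\\
OR gate & some predecessor is built & at most $k^j$ & $g^j=k^{2j}$\\
\bottomrule
\end{tabular}

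\smallskip
{\small Each predecessor is taken to be either fully built or not begun.}
\end{table}

\subsection{The Three Bounds}

Building a gate of height $j$ too early costs about $g^j$ labels. Reaching the output of its block properly requires more than $g$ children, each of which costs about $g^{j-1}$. The tags make these costs add up.

\begin{proposition}[Lower Bound]\label{prop:lower}
If $M$ accepts no set of at most $g$ inputs, then $\cw(G)\ge g^C/2$.
\end{proposition}

A light accepted input lets us reach the collector through a thin subtree. Once the collector is built the tags cost nothing, and the rest of the tower can be built in the standard order.

\begin{proposition}[Upper Bound]\label{prop:upper}
If $M$ accepts a set of at most $k$ inputs, then $\lcw(G)\le 3(C+1)\,s\,m\,k^C$.
\end{proposition}

Both proofs are in the Appendix. The third bound does not depend on which sets $M$ accepts.

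\begin{proposition}[Cut-Rank]\label{prop:rank}
List the sets $V_u$ consecutively in the standard order. Every prefix then has cut-rank at most $2m\bigl((C+1)s+1\bigr)$.
\end{proposition}

\begin{proof}
Partition the edges into families: the tag edges, and for each node $a$ the wire edges between $V_a$ and the successors of $a$. In the tag family, the neighborhood of a vertex of $V_\rho$ depends only on its column. In the family of $a$, the same holds for a vertex of $V_a$. Each family thus contributes two submatrices of rank at most $m$ to any cut. If the prefix ends in $V_v$, the family of $a$ crosses the cut only when $a\in L(v)$. Lemma~\ref{lem:frontier} gives the bound.
\end{proof}

\section{Boolean-Width, Mim-Width, and Sim-Width}\label{sec:relatives}

Three other measures of a cut $(S,V(G)\setminus S)$ are in common use:
\begin{itemize}
\item $\bool(S)$ is the logarithm of the number of distinct sets that arise as the neighborhood, outside $S$, of a subset of $S$;
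\item $\mim(S)$ is the size of a largest induced matching in the bipartite graph of cut edges;
\item $\simv(S)$ is the size of a largest matching of cut edges that is induced in $G$.
\end{itemize}
Consider trees of maximum degree three whose leaves are the vertices of $G$. Each edge of such a tree defines a cut. The \textit{Boolean-width}, \textit{mim-width} and \textit{sim-width} minimize, over these trees, the largest value of the respective measure on a cut of the tree.

\begin{lemma}[Comparison of the Measures; \citealp{bv}]\label{lem:compare}
For every $S$,
\[
\simv(S)\le\mim(S)\le\bool(S)\le\mim(S)\log(N+1).
\]
\end{lemma}

\begin{proof}
The first inequality is immediate. The subsets of one side of an induced matching have distinct neighborhoods, which gives the second. For the third, take an inclusion-minimal $X\subseteq S$ with a given neighborhood outside $S$. Each member of $X$ has a private neighbor there, so $|X|\le\mim(S)$.
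\end{proof}

\begin{theorem}[Optimal Gap for the Three Relatives]\label{thm:relatives}
For every $\varepsilon\in(0,1/2)$ it is NP-hard to distinguish $N$-vertex graphs of sim-width at least $N^{1-\varepsilon}$ from graphs in which every cut has $\bool(S)\le N^{\varepsilon}$. Hence for every $\eta>0$ the values of Boolean-width, mim-width and sim-width are NP-hard to approximate within $N^{1-\eta}$.
\end{theorem}

The proof is in the Appendix. All three widths are at most $N$, so the exponent cannot be improved. The theorem concerns estimating the width, a task that includes evaluating the cuts. For clique-width a given expression is easy to evaluate, and Theorem~\ref{thm:main} also shows that good expressions are hard to find.

\section{Conclusion}\label{sec:conclusion}

Clique-width is NP-hard to approximate within a polynomial factor, and an order of small cut-rank does not remove the difficulty. For Boolean-width, mim-width and sim-width the approximability exponent is exactly one.

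I have not determined the exact exponent for clique-width, which Theorem~\ref{thm:main} places between $1/2$ and $1$. The square root comes from the OR gate, and no better gate of this kind exists. Two vertices of $S\cap T$ that are equivalent in both $S$ and $T$ are equivalent in $S\cap T$, so $c(S\cap T)\le c(S)\,c(T)$. A group that costs $t$ labels together with either of two disjoint inputs therefore costs at most $t^2$ with neither. A larger exponent would need a reduction that avoids such disjunctions. The graphs built here have small rank-width, so they also leave open whether rank-width is hard to approximate within a polynomial factor.

\appendix

\section{The Circuit Construction}\label{app:construction}

The \textit{code} of a string $x\in\{0,1\}^i$ is the vector $X$ with entries $X(j,\gamma)$, for $j\in[i]$ and $\gamma\in\{0,1\}$, that equal $1$ exactly when $x_j=\gamma$. For a Boolean circuit $B$, De Morgan's laws give a negation-free circuit $B^+$, of size linear in that of $B$, such that $B^+(X)=B(x)$ whenever $X$ is the code of $x$. Write $\operatorname{val}(x)$ for the integer with binary expansion $x$, so that $\operatorname{val}(x\beta)=2\operatorname{val}(x)+\beta$.

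\begin{algorithm}[The Monotone Decoder]\label{alg:decoder}
\textbf{Input:} A 3-CNF formula $\varphi$ on $n\ge2$ variables, an integer $g$, and the map $\Gamma$ of Theorem~\ref{thm:guv} for $K=4g$. Strings shorter than $n$ are padded with zeros before $\Gamma$ is applied.

\textbf{Output:} A monotone circuit $M$ with inputs $y_{i,t}$, for $i\in[n]$ and $t\in[R]$.

\textbf{Procedure:} Carry out steps 1 to 4 for each prime $p$ among the first $16n^2g^2+1$ primes, and then step 5. Below, $a$ and $a'$ are residues modulo $p$, and $\beta$ and $\gamma$ are bits.
\begin{enumerate}
\item \textit{Initialize.} For each $i$ and $a$ the circuit has a flag $O_{i,a}$ and a register $X_{i,a}$ of $2i$ wires. Set $O_{0,0}=1$, and $O_{0,a}=0$ for $a\ne0$.
\item \textit{Test each extension.} Let $B_{i,\beta,d,t}$ be a Boolean circuit that tests, on $x\in\{0,1\}^{i-1}$, whether $\Gamma(x\beta,d)=t$. Set
\[
F_{i,a,\beta}=O_{i-1,a}\wedge\bigwedge_{d\in[D]}\ \bigvee_{t\in[R]}\Bigl(y_{i,t}\wedge B^+_{i,\beta,d,t}(X_{i-1,a})\Bigr).
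\]
\item \textit{Store the extensions that pass.} With congruences taken modulo $p$, set
\begin{align*}
O_{i,a'}&=\bigvee_{(a,\beta):\,2a+\beta\equiv a'}F_{i,a,\beta},\\
X_{i,a'}(j,\gamma)&=\bigvee_{(a,\beta):\,2a+\beta\equiv a'}\bigl(F_{i,a,\beta}\wedge X_{i-1,a}(j,\gamma)\bigr)\qquad(j<i),\\
X_{i,a'}(i,\gamma)&=\bigvee_{a:\,2a+\gamma\equiv a'}F_{i,a,\gamma}.
\end{align*}
\item \textit{Check the formula.} Set $M_p=\bigvee_a\bigl(O_{n,a}\wedge\varphi^+(X_{n,a})\bigr)$.
\item \textit{Combine.} Set $M=\bigl(\bigwedge_pM_p\bigr)\vee\bigl(\bigwedge_{i,t}y_{i,t}\bigr)$. Expand to gates with two predecessors, propagate constants, and bypass gates that are left with a single distinct predecessor.
\end{enumerate}
\end{algorithm}

The circuit accepts the set of all inputs. It rejects every set that contains no $y_{i,t}$ for some $i$, because all flags from level $i$ onward are then false. So it is neither a constant nor a single input, and step 5 leaves a monotone circuit in the sense of Section~\ref{sec:circuits}.

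\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
\textit{Parameters.} Use Theorem~\ref{thm:guv} with $\alpha=\delta/2$. Since $\log K\le n$, there is a constant $e$, depending only on $\delta$, with $D\le n^e$ for all large $n$ and all admissible $K$. Fix an integer $A\ge\max\{e+1,(2e+2)/\delta\}$. Let $k$ be the power of two in $[n^A,2n^A)$, and put $g=k^2$ and $K=4g$. For large $n$ we have $K\le2^n$. Let $M$ be the output of Algorithm~\ref{alg:decoder}.

The number of inputs is $r=nR$. Expansion of a set of $K$ strings gives $R\ge DK/2\ge2g$, so $r>g$. In the other direction, for large $n$,
\[
r\le 4^{1+\delta/2}\,n^{2e+1}\,g^{1+\delta/2}\le g^{1+\delta},
\]
because $g^{\delta/2}=k^{\delta}\ge n^{2e+2}$. The primes used are polynomially bounded in $n$, by Chebyshev's estimate. The circuits $B_{i,\beta,d,t}$ can be built in polynomial time, since $\Gamma$ is computable in polynomial time. After repeated clauses are deleted, $\varphi$ has $O(n^3)$ clauses. Hence $M$ is built in polynomial time, and $s\le g^b$ for a constant $b$ that depends only on $\delta$.

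\textit{Part 1.} Let $w$ satisfy $\varphi$, and write $w^i$ for its prefix of length $i$. Set $y_{i,t}=1$ exactly when $t=\Gamma(w^i,d)$ for some $d$. At most $nD\le k$ inputs are true. Fix $p$, and let $a_i$ be the residue of $\operatorname{val}(w^i)$.

We show by induction on $i$ that $O_{i,a_i}=1$ and that $X_{i,a_i}$ is entrywise at least the code of $w^i$. This holds for $i=0$. Assume it for $i-1$. By monotonicity, $B^+_{i,w_i,d,t}(X_{i-1,a_{i-1}})=1$ for $t=\Gamma(w^i,d)$, and $y_{i,t}=1$ for that $t$. So $F_{i,a_{i-1},w_i}=1$, and step 3 gives the claim for $i$. At $i=n$, monotonicity gives $\varphi^+(X_{n,a_n})=1$. Thus every $M_p$ accepts, and so does $M$.

\textit{Part 2: few prefixes survive.} Let at most $g$ inputs be true. Let $W_0$ contain only the empty string, and put
\[
W_i=\{x\beta:\ x\in W_{i-1},\ \beta\in\{0,1\},\ y_{i,\Gamma(x\beta,d)}=1\text{ for all }d\in[D]\}.
\]
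If $W_i$ contained $K=4g$ strings, their images under $\Gamma$ would number at least $2gD>g$, and each image would index a true input. Hence $|W_i|<4g$.

\textit{Part 2: some prime separates them.} Over all $i$, there are at most $16ng^2$ pairs of distinct strings lying in a common $W_i$. The values of such a pair differ by a positive integer below $2^n$, which has fewer than $n$ prime factors. So one of the primes used, say $p$, divides none of these differences. For each $i$, the strings of $W_i$ then have distinct residues modulo $p$.

\textit{Part 2: the registers are exact.} For this $p$, we show by induction on $i$ that $O_{i,a}=1$ exactly when $W_i$ has a string of residue $a$, and that $X_{i,a}$ is then the code of that string. This holds for $i=0$. Assume it for $i-1$. Whenever $O_{i-1,a}=1$, the circuits $B^+$ of step 2 receive an exact code. So $F_{i,a,\beta}=1$ exactly when the string $x\in W_{i-1}$ of residue $a$ exists and $x\beta\in W_i$. Distinct pairs $(a,\beta)$ with $F_{i,a,\beta}=1$ give distinct strings of $W_i$, and these have distinct residues. For each $a'$, at most one pair with $2a+\beta\equiv a'$ therefore has $F_{i,a,\beta}=1$. Step 3 stores the code of the corresponding string, which completes the induction.

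It follows that $M_p$ accepts only if $W_n$ contains a satisfying assignment. If $\varphi$ is unsatisfiable, $M_p$ rejects. The conjunction of all inputs is false as well, because $g<r$. Hence $M$ rejects.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
\textit{Choice of the cut.} Fix any expression for $G$. Take a minimal subexpression whose vertex set $S$ contains at least half of some column of $\rho$. A column of $\rho$ has $g^C\ge4$ vertices, so this subexpression is not a single vertex, and by minimality it is a union. Each operand contains less than half of every column of $\rho$. Hence every column of $\rho$ has a vertex outside $S$. By Lemma~\ref{lem:labels} it suffices to show that $c(S)\ge g^C/2$.

Call a node \textit{active} if at least half of one of its columns lies in $S$. The collector is active. Every column of an inactive node has a vertex outside $S$. Call a node \textit{forged} if it is active and is one of the following:
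\begin{itemize}
\item a leaf;
\item an AND gate with an inactive predecessor;
\item an OR gate with two inactive predecessors.
\end{itemize}

\textit{A forged node costs half its weight.} Let $u$ be forged and of height $j$. We show that $S\cap V_u$ meets at least $g^j/2$ classes. For a leaf this is clear. For a gate, some column of $u$ has at least $g^j/2$ vertices in $S$, and they have distinct rows. Take two of these rows, $z\neq\tilde z$. Some inactive predecessor $a$ has $z^a\ne\tilde z^a$: at an AND gate the inactive predecessor reads the whole row, and at an OR gate the two inactive predecessors read it between them. Let $z^a$ and $\tilde z^a$ differ in position $\iota'$, and note that $\iota'\le2\lambda C\le m$. Column $\iota'$ of $a$ has a vertex outside $S$, and that vertex is adjacent to exactly one of our two vertices.

If $\rho$ or $o$ is forged, this already gives $c(S)\ge g^C/2$. Assume that neither is. Then $o$ is active, and every forged node has a tag.

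\textit{The costs add.} Let $u\ne u'$ be forged, with tags that differ in position $\iota$. Column $\iota$ of $\rho$ has a vertex outside $S$. That vertex is adjacent to all of one of $V_u,V_{u'}$ and to none of the other. So no class meets both sets, and $c(S)$ is at least half the total weight of the forged nodes.

\textit{The total weight is large.} We show by induction on $j$ that if the output of a block of height $j$ is active, then the forged nodes in that block and its descendants have total weight at least $g^j$. For $j=0$ the active leaf is forged and has weight $1$. Let $j\ge1$. If the block contains a forged gate, that gate has weight $g^j$. Otherwise let $Y$ be the set of inputs of the block that are active, and evaluate $M$ on $Y$. Going through the gates with predecessors first shows that every active gate is true. So $M$ accepts $Y$, and $|Y|>g$. The members of $Y$ are the outputs of distinct children, whose subtrees are disjoint. By induction each of these subtrees holds forged weight at least $g^{j-1}$, which proves the claim.

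The top block has the active output $o$, so $c(S)\ge g^C/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
\textit{The true nodes.} Let $M$ accept $Y$, with $|Y|\le k$. Select the top block, and for each selected block of positive height select the children indexed by $Y$. At most $k^{C-j}$ blocks of height $j$ are selected. Make the selected leaves true and the other leaves false, and evaluate the tower. By induction on height, the output of every selected block is true, so $o$ and $\rho$ are true. All leaves below an unselected block are false, and $M$ has no constants, so every node of such a block is false.

\textit{The order.} List the true nodes in the standard order, and then the false nodes in the standard order. Replace each node $u$ by the vertices of $V_u$, in any order. Let $S$ be a prefix whose last vertex lies in $V_v$. Call a node $u$ \textit{finished} if $V_u\subseteq S$.

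The neighbors of a vertex $(u,\iota,z)$ are of three kinds. Those in successors of $u$ are determined by $(u,\iota)$. Those reached by tag edges are also determined by $(u,\iota)$. Those in a predecessor $a$ are determined by $u$ and $z^a$, and they all lie in $S$ if $a$ is finished.

\textit{Classes that meet true nodes.} Let $u$ be a true node of height $j$ that meets $S$. Its true predecessors are finished. If $u$ is a leaf or an AND gate, then $S\cap V_u$ meets at most $m$ classes. If $u$ is an OR gate, at most one predecessor is unfinished, and that predecessor reads $\lambda j$ bits. So $S\cap V_u$ meets at most $mk^j$ classes. Counting the collector separately, the true nodes meet at most
\[
m+\sum_{j=0}^{C}k^{C-j}\cdot s\cdot mk^j=m+(C+1)\,s\,m\,k^C
\]
classes.

\textit{Classes that meet false nodes.} Suppose a false node $u$ meets $S$. Then $v$ is false, and $u$ is at or before $v$ in the standard order. All true nodes are finished, the collector among them, and so is every node before $v$ in the standard order. In particular the predecessors of $u$ are finished, so $S\cap V_u$ meets at most $m$ classes. If $u\notin L(v)$, its successors are finished too, and its vertices lie in the single class that has no neighbor outside $S$. By Lemma~\ref{lem:frontier}, the false nodes meet at most $1+(C+1)sm$ classes.

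Adding the two counts and applying Lemma~\ref{lem:labels} gives
\[
\lcw(G)\le(C+1)smk^C+(C+1)sm+m+2\le3(C+1)smk^C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:circuit} with $\delta=\varepsilon/2$, and let $b$ be its constant. Fix an integer $C\ge2(b+1)/\varepsilon$. By adding unused variables to $\varphi$, we may assume that $g$ exceeds any given constant. Let $G$ be the graph of Definition~\ref{def:graph}, with the order of Proposition~\ref{prop:rank}. Since $C$ is a constant, $G$ is built in polynomial time and $m=O(\log g)$.

\textit{Size.} There are $r^{C-j}$ blocks of height $j$. Each has at most $s$ nodes, and each of those nodes has $mg^j$ vertices. The collector has $mg^C$ vertices. Using $g<r\le g^{1+\delta}$ and $s\le g^b$, for large $g$ we obtain
\[
g^C\le N\le(C+2)\,s\,m\,r^C\le g^{(1+\delta)C+b+1}\le g^{(1+\varepsilon)C}.
\]

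\textit{The three claims.} If $\varphi$ is satisfiable, Proposition~\ref{prop:upper} gives
\[
\lcw(G)\le g^{C/2+b+1}\le N^{1/2+\varepsilon}.
\]
If $\varphi$ is unsatisfiable, Proposition~\ref{prop:lower} gives
\[
\cw(G)\ge\tfrac12g^C\ge\tfrac12N^{1/(1+\varepsilon)}\ge N^{1-\varepsilon},
\]
where the last step holds for large $N$ because $1/(1+\varepsilon)>1-\varepsilon$. In both cases Proposition~\ref{prop:rank} bounds every cut-rank by $g^{b+1}\le N^{\varepsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relatives}]
Write $\alpha(H)$ for the independence number of a graph $H$. For every $\delta\in(0,1/2)$ it is NP-hard to distinguish $n$-vertex graphs with $\alpha(H)\ge n^{1-\delta}$ from those with $\alpha(H)\le n^{\delta}$ \citep{hastad,zuckerman}. Take $\delta=\varepsilon/3$ and an integer $C\ge3/\varepsilon$, and assume that $n$ is large.

Let $G$ have vertex set $V(H)^C$, so that $N=n^C$. Join $x$ and $y$ by a \textit{conflict edge} if $x_iy_i\in E(H)$ for some $i$. Join them by a \textit{line edge in direction $i$} if they differ in coordinate $i$ alone. An edge may be of both kinds.

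\textit{A large independent set.} Let $I$ be independent in $H$, with $a=|I|\ge n^{1-\delta}$. The subgraph induced by $I^C$ has only line edges, and its degrees are below $Ca$. Every tree in the definition of sim-width has an edge whose cut $S$ leaves at least a third of $I^C$ on each side.

For each of the at least $\frac29a^{2C}$ pairs $x\in S\cap I^C$ and $y\in I^C\setminus S$, walk from $x$ to $y$ by changing the coordinates from left to right. The walk uses an edge from $S$ to its complement. A directed edge in direction $i$ fixes $y_1,\dots,y_i$ and $x_i,\dots,x_C$, so at most $a^{C-1}$ walks use it. Hence at least $\frac29a^{C+1}$ edges inside $I^C$ cross the cut. Choose an induced matching among them greedily. Each choice rules out at most $2(Ca)^2$ edges, so
\[
\simv(S)\ge\frac{a^{C-1}}{9C^2}\ge\frac{N^{1-2\varepsilon/3}}{9C^2}\ge N^{1-\varepsilon}.
\]

\textit{No large independent set.} Let $\alpha(H)\le n^{\delta}$, and fix any cut $S$. Let the edges $x^{\ell}y^{\ell}$, with $x^\ell\in S$, form an induced matching in the bipartite graph of cut edges. Then $x^{\ell}$ and $y^{\ell'}$ are distinct and nonadjacent whenever $\ell\ne\ell'$.

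Mark each conflict edge of the matching with a pair $(i,x^\ell_i)$ such that $x^\ell_iy^\ell_i\in E(H)$. If $\ell\neq\ell'$ had the same mark, then $x^{\ell'}$ would be adjacent to $y^{\ell}$. So the matching has at most $Cn$ conflict edges.

Now consider its line edges in one direction $i$. Let $t^\ell$ be the $(C-1)$-tuple of coordinates that $x^\ell$ and $y^\ell$ share. These tuples are distinct, since $t^\ell=t^{\ell'}$ would put a line edge between $x^\ell$ and $y^{\ell'}$. In each coordinate their values form an independent set of $H$, since adjacent values would put a conflict edge between $x^\ell$ and $y^{\ell'}$. So each direction has at most $\alpha(H)^{C-1}$ line edges.

Thus $\mim(S)\le Cn+Cn^{\delta C}\le2CN^{\varepsilon/3}$, and Lemma~\ref{lem:compare} gives $\bool(S)\le N^{\varepsilon}$ for large $N$. The same lemma places mim-width between sim-width and Boolean-width. All three widths are therefore at least $N^{1-\varepsilon}$ in the first case and at most $N^{\varepsilon}$ in the second. Taking $\varepsilon<\eta/2$ gives the last sentence of the theorem.
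\end{proof}

\end{document}
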